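\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem*{propA}{Proposition A}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{The optimal curvature growth estimate for the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in every dimension the identity maximizes the cubic form $\la R^{2}+R^{\#},R\ra$ on the unit sphere of algebraic curvature tensors. Consequently the Ricci flow of a complete $n$-manifold with $|Rm|\leq K$ exists for time at least $\sqrt{n/(2n-2)}\,K^{-1}$, and only spherical space forms become singular that early. We also obtain the optimal lower bound on the rate of curvature blow up, optimal gap theorems for ancient solutions and shrinking solitons, and an asymptotically optimal constant in Huisken's inequality for the Weyl tensor.
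\end{abstract}

\section{Introduction}

Under the Ricci flow the norm of the curvature satisfies a heat inequality with a cubic reaction term. This gives Hamilton's doubling time estimate and the Type I lower bound at a singular time, usually stated as $\sup|Rm|\geq\frac{1}{8(T-t)}$, see \cite{CLN}. The same cubic term governs the pinching theorem of Huisken \cite{Hu} and the Bochner formula on Einstein manifolds, and it is the potential of the ordinary differential equation studied by B\"ohm and Wilking \cite{BW}. The best constant in the doubling time estimate is the maximum of this potential. The difficulty in finding it lies in the Weyl curvature, whose cubic term is well understood in dimension four but much less so in higher dimensions, see \cite{BCDM}, \cite{Po}. In this paper we find the maximum in all dimensions. We first fix our conventions.

\begin{definition}
Let $\cC$ be the space of algebraic curvature tensors on $V=\mathbb{R}^{n}$, $n\geq2$, with $|R|^{2}=R_{ijkl}R_{ijkl}$ and $Rc_{jl}=R_{ijil}$. The tensor of the unit sphere is $I_{ijkl}=\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk}$. We write
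\[
Q(R)_{ijkl}=\tfrac12R_{ijpq}R_{klpq}+R_{ipkq}R_{jplq}-R_{iplq}R_{jpkq}
\]
for the tensor $R^{2}+R^{\#}$, and we put $c_{n}=\sqrt{2(n-1)/n}$.
\end{definition}

\begin{definition}
For a Ricci flow $(M^{n},g(t))$ let $K(t)=\sup_{M}|Rm[g(t)]|$. All flows are connected and complete, with $K$ bounded on compact time intervals. The lifespan of a complete metric of bounded curvature is the maximal existence time of the flow that starts from it, see \cite{Sh}, \cite{CZ}.
\end{definition}

Our main result is as follows.

\begin{mtheorem}
Every $R\in\cC$ satisfies
\[
\la Q(R),R\ra\leq\frac{c_{n}}{2}|R|^{3}=\sqrt{\frac{n-1}{2n}}\,|R|^{3}.
\]
Equality holds exactly when $R$ is a nonnegative multiple of $I$, or when $n=4$ and $R$ is a positive multiple of the Weyl tensor of $\mathbb{CP}^{2}$ in some orthonormal frame.
\end{mtheorem}

\begin{remark}
For Weyl tensors, inequalities $\la Q(W),W\ra\leq C(n)|W|^{3}$ go back to \cite{Hu}, where the sharp value $C(4)=\sqrt6/4$ is found. The constants in common use are $C(5)=1$, $C(6)=\sqrt{70}/(2\sqrt3)$ and $C(n)=5/2$ for $n\geq7$, see \cite{Ca}, \cite{BCDM}. The Main Theorem gives $C(n)^{2}<\frac{n-1}{2n}$ for all $n\geq5$, while the Weyl tensor of $S^{n/2}\times S^{n/2}$ shows that $C(n)^{2}\geq\frac{n-1}{2n}\cdot\frac{n-2}{n}$ for even $n$. A conjecture of B\"ohm and Wilking, discussed in \cite{Po}, predicts that the best $C(n)$ is attained by $\mathbb{CP}^{2}$ in low dimensions and by a product of two spheres in high dimensions. We understand that they have unpublished results in sufficiently high dimensions. The conjecture would imply the Main Theorem, by Lemma \ref{ricci} below. We neither use nor prove it.
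\end{remark}

We will draw the following geometric conclusions.

\begin{thm}\label{thm1}
Along a nonflat Ricci flow the function $K(t)^{-1}+c_{n}t$ is nondecreasing. In particular a complete nonflat metric of bounded curvature has lifespan
\[
T\geq\frac{1}{c_{n}K(0)},
\]
with equality if and only if it has constant positive curvature. If $T<\infty$ then $(T-t)K(t)\geq c_{n}^{-1}$ for all $t$. If moreover $n\geq3$ and $\liminf_{t\to T}(T-t)K(t)=c_{n}^{-1}$, then $M$ is closed and the flow shrinks to a round point.
\end{thm}

\begin{remark}
Thus $T\geq1/(\sqrt2K(0))$ in all dimensions, and $\sqrt2$ cannot be lowered.
\end{remark}

\begin{thm}\label{thm2}
A nonflat ancient Ricci flow of dimension $n\geq3$ satisfies $\liminf_{t\to-\infty}|t|K(t)\geq c_{n}^{-1}$, with equality only for shrinking spherical space forms. A complete shrinking soliton $Rc+\nabla^{2}f=\frac12g$ with $|Rm|^{2}\leq\frac{n}{2(n-1)}$ is flat or a spherical space form.
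\end{thm}

\begin{thm}\label{thm3}
A closed Einstein manifold of dimension $n\geq5$ with $Rc=\Lambda g$, $\Lambda>0$, and $|W|^{2}\leq\frac{2n}{n-1}\Lambda^{2}$ has constant curvature.
\end{thm}

\begin{remark}
The hypothesis says that the Weyl part of the curvature is no longer than its scalar part. On $S^{n/2}\times S^{n/2}$ the value of $|W|^{2}$ exceeds this bound only by the factor $\frac{n}{n-2}$.
\end{remark}

Here is the plan of the proof. A maximizer of unit length satisfies $Q(R)=\mu R$. In Section 2 we treat the elementary case $Rc\neq0$, which leaves us with a Weyl tensor $W$ that we may assume to involve all $n$ directions. In Section 3 we express the quartic invariants of $W$ through $\mu$ and five nonnegative numbers, and find three linear inequalities between them. Section 4 adds two more, by decomposing $W\otimes W$ under the orthogonal group.

The main observation is in Section 5. The tensors $W(v,\cdot,\cdot,\cdot)$ are eigenvectors, with eigenvalue $\mu$, of a natural operator on $3$-tensors. So $\mu$ has multiplicity at least $n$, and the traces of powers of this operator yield a sixth inequality. In Section 6 we show that the six inequalities are incompatible when $\mu\geq c_{n}/2$. Section 7 contains the applications.

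\section{Critical Curvature Tensors}

Recall from \cite{Hu}, \cite{BW} that $\la Q(R),R\ra$ has gradient $3Q(R)$ on $\cC$, and that $Rc(Q(R))_{ik}=R_{ijkl}Rc_{jl}$. So a maximizer on the unit sphere satisfies $Q(R)=\mu R$, where $\mu$ is the maximum. Since $Q(I)=(n-1)I$ and $|I|^{2}=2n(n-1)$, we have $\mu\geq c_{n}/2$.

\begin{lem}\label{ricci}
If $|R|=1$, $Q(R)=\mu R$ and $Rc\neq0$, then $\mu\leq c_{n}/2$, with equality only for $R=I/|I|$.
\end{lem}

\begin{proof}
Let $S=Rc/|Rc|$ and $(S\wedge S)_{ijkl}=S_{ik}S_{jl}-S_{il}S_{jk}$. Taking the Ricci tensor of the equation gives
\[
\mu=R_{ijkl}S_{ik}S_{jl}=\tfrac12\la R,S\wedge S\ra,\qquad|S\wedge S|^{2}=2(1-\tr S^{4})\leq c_{n}^{2}.
\]
In the case of equality $R$ is a positive multiple of $S\wedge S$ and $S^{2}=g/n$. The Ricci tensor $(\tr S)S-S^{2}$ of $S\wedge S$ is then a multiple of $S$, so $S$ is a multiple of $g$.
\end{proof}

\begin{definition}
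A critical Weyl tensor is a $W\in\cC$ with $Rc(W)=0$, $|W|=1$ and $Q(W)=\mu W$ for some $\mu>0$. We call it full if the matrix $B_{ij}=W_{iklm}W_{jklm}$ is invertible. We write $m=\mu^{2}$.
\end{definition}

Most of the paper is spent on the following statement.

\begin{propA}
A full critical Weyl tensor in dimension $n\geq5$ has $m<\frac{n-1}{2n}$.
\end{propA}

From now until Section 6, $W$ is a critical Weyl tensor and $n\geq4$. Matrices carry the norm $|h|^{2}=h_{ij}h_{ij}$. Define a symmetric operator $X$ on $V\otimes V$ by $(Xh)_{ik}=W_{ijkl}h_{jl}$. It preserves symmetric and skew matrices, and $Xg=0$. By the Bianchi identity $(X\omega)_{ik}=\frac12W_{ikjl}\omega_{jl}$ for skew $\omega$. Let $S_{\alpha}$ and $\omega_{a}$ be orthonormal eigenbases of the symmetric and the skew matrices, with eigenvalues $\sigma_{\alpha}$ and $\lambda_{a}$. Then
\[
W_{ijkl}=2\sum\lambda_{a}(\omega_{a})_{ij}(\omega_{a})_{kl},\qquad X=2\sum\lambda_{a}\,\omega_{a}\otimes\omega_{a},
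\]
where in the second formula the $\omega_{a}$ act on $V$. It follows that $\sum\lambda_{a}^{2}=\frac14$, $\sum\sigma_{\alpha}^{2}=\frac34$ and
\begin{equation}\label{basic}
\begin{gathered}
\sum\lambda_{a}^{2}\omega_{a}^{2}=-\tfrac14B,\qquad\sum\sigma_{\alpha}^{2}S_{\alpha}^{2}=\tfrac34B,\\
\sum\lambda_{b}\omega_{b}^{2}=0,\qquad2\sum_{b}\lambda_{b}\omega_{b}\omega_{a}\omega_{b}=-\lambda_{a}\omega_{a}.
\end{gathered}
\end{equation}
We will use the invariants
\[
s=\sum\sigma_{\alpha}^{3},\quad l=\sum\lambda_{a}^{3},\quad p=\sum\sigma_{\alpha}^{4},\quad q=\sum\lambda_{a}^{4},\quad\beta=|B|^{2},
\]
\[
J_{0}=\sum\sigma_{\alpha}^{2}\sigma_{\gamma}^{2}\tr(S_{\alpha}S_{\gamma}S_{\alpha}S_{\gamma}),\qquad J_{1}=\sum\sigma_{\alpha}^{2}\lambda_{a}^{2}\tr(S_{\alpha}\omega_{a}S_{\alpha}\omega_{a}),
\]
\[
J_{2}=\sum\lambda_{a}^{2}\lambda_{b}^{2}\tr(\omega_{a}\omega_{b}\omega_{a}\omega_{b}),\qquad\Pi=q-2J_{2}.
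\]

\begin{lem}\label{eigen}
We have $\mu=2s+6l$, $\ \mu s=p-J_{0}-3J_{1}$ and $\mu l=q-J_{1}+J_{2}$.
\end{lem}

\begin{proof}
Since $W_{ipkq}W_{jplq}=(X^{2})_{ik,jl}$ we have, suppressing the labels $\alpha$ and $a$,
\[
Q(W)_{ijkl}=\sum\sigma^{2}(S_{ik}S_{jl}-S_{il}S_{jk})+\sum\lambda^{2}(2\omega_{ij}\omega_{kl}+\omega_{ik}\omega_{jl}-\omega_{il}\omega_{jk}).
\]
Pair $Q(W)=\mu W$ in turn with $W_{ijkl}$, with $\sum\sigma^{2}S_{ik}S_{jl}$ and with $\sum\lambda^{2}\omega_{ik}\omega_{jl}$.
\end{proof}

Next we look at the eigenvalues $\lambda_{a}$ one at a time. Put
\[
r_{a}=\mu\lambda_{a}-\lambda_{a}^{2},\qquad\rho_{a}=\sum_{b}\lambda_{b}^{2}|[\omega_{a},\omega_{b}]|^{2}.
\]
We write $\omega\cdot W$ for the action of $\omega\in\mathfrak{so}(n)$ on $W$, as is usual in the Bochner technique, see \cite{PW}.

\begin{lem}\label{comm}
The following hold.

$1)$ $r_{a}=\sum_{b,c}\lambda_{b}\lambda_{c}\la[\omega_{a},\omega_{b}],\omega_{c}\ra^{2}$ and $|\omega_{a}\cdot W|^{2}=8(\rho_{a}-r_{a})$.

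$2)$ $|r_{a}|\leq\rho_{a}\leq\frac14-\lambda_{a}^{2}$.

$3)$ $\sum\lambda_{a}\rho_{a}=-l$, $\ \sum\lambda_{a}^{2}\rho_{a}=\frac{\beta}{8}-2J_{2}$ and $\sum\lambda_{a}^{2}r_{a}=J_{2}-J_{1}$.
\end{lem}

\begin{proof}
Pair $Q(W)=\mu W$ with $(\omega_{a})_{ij}(\omega_{a})_{kl}$. This gives $r_{a}=4\sum\lambda_{b}\lambda_{c}\tr(\omega_{a}\omega_{b}\omega_{c})^{2}$, which is the first formula. Also
\[
|\omega_{a}\cdot W|^{2}=4\sum_{b,c}(\lambda_{b}-\lambda_{c})^{2}\la[\omega_{a},\omega_{b}],\omega_{c}\ra^{2}=8(\rho_{a}-r_{a}).
\]
The inequality $|r_{a}|\leq\rho_{a}$ follows from $2|\lambda_{b}\lambda_{c}|\leq\lambda_{b}^{2}+\lambda_{c}^{2}$.

For skew matrices $|[\omega,\eta]|\leq|\omega||\eta|$, an inequality used by Bourguignon and Lawson \cite{BL}. Indeed if $\omega$ has eigenvalues $\pm\sqrt{-1}\,x_{j}$, then the eigenvalues of $\mathrm{ad}_{\omega}$ have modulus at most $\max_{j\neq k}(|x_{j}|+|x_{k}|)\leq(2\sum x_{j}^{2})^{1/2}=|\omega|$. As the term $b=a$ in $\rho_{a}$ vanishes, this proves $2)$.

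For $3)$ use $|[\omega,\eta]|^{2}=2\tr(\omega^{2}\eta^{2})-2\tr(\omega\eta\omega\eta)$ together with (\ref{basic}) and Lemma \ref{eigen}.
\end{proof}

\section{Quartic Invariants}

We use the standard description of tensors by Young diagrams, see \cite{We}, \cite{Ma}. Write $[\nu]$ for the irreducible $GL(n)$-module with partition $\nu$, and $c(\nu)$ for the sum of the contents (column minus row) of the boxes of $\nu$. On tensors of symmetry type $\nu$ the sum of all transpositions of slots acts by $c(\nu)$.

Let $\cT\cong[21]$ be the space of tensors $T_{jkl}$ that are skew in $k,l$ and have vanishing cyclic sum. We have $\cC\cong[22]$ and
\begin{equation}\label{pleth}
\begin{gathered}
S^{2}\cT=[42]\oplus[321]\oplus[3111]\oplus[222],\\
S^{2}\cC=[44]\oplus[422]\oplus[3311]\oplus[2222].
\end{gathered}
\end{equation}
Linear combinations of permutations of slots are $GL(n)$-equivariant, and so are their adjoints. By Schur's lemma such a map is, on each summand in (\ref{pleth}), a multiple of an isometry. The multiple does not depend on $n$.

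\begin{definition}
Let $\Theta_{jkl,j'k'l'}=W_{ijkl}W_{ij'k'l'}\in S^{2}\cT$. Let $\Theta_{1},\dots,\Theta_{4}$ be its components, in the order of (\ref{pleth}), and put $w_{i}=|\Theta_{i}|^{2}$.
\end{definition}

We identify a skew matrix $\alpha$ with the form $\frac12\alpha_{ij}e^{i}\wedge e^{j}$. On forms of degree three and four we use the norm in which the monomials in the $e^{i}$ are orthonormal. For skew matrices we then have
\begin{equation}\label{wedge}
\la\alpha\wedge\alpha',\gamma\wedge\gamma'\ra=\tfrac14\la\alpha,\gamma\ra\la\alpha',\gamma'\ra+\tfrac14\la\alpha,\gamma'\ra\la\alpha',\gamma\ra-\tr(\alpha\gamma\alpha'\gamma').
\end{equation}
Let $\Omega^{ij}$ be the skew matrix $W_{ij\cdot\cdot}$, and define the $4$-forms
\[
N^{jk}=\sum_{i}\Omega^{ij}\wedge\Omega^{ik},\qquad P=\sum_{j}N^{jj}=4\sum\lambda_{a}^{2}\,\omega_{a}\wedge\omega_{a}.
\]
By (\ref{wedge}) we have $|P|^{2}=8\Pi$. In particular $\Pi\geq0$.

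\begin{lem}\label{table}
We have $|N|^{2}=w_{3}$. Moreover $\beta,J_{0},J_{1},J_{2}$ are the linear combinations of the $w_{i}$ with the coefficients
\[
\begin{array}{c|cccc}
 & w_{1} & w_{2} & w_{3} & w_{4}\\ \hline
\beta & 1 & 1 & 1 & 1\\
J_{0} & 5/16 & 0 & -9/16 & 9/16\\
J_{1} & 1/16 & 1/16 & -1/16 & -3/16\\
J_{2} & 1/16 & -1/24 & 1/48 & -1/48
\end{array}
\]
\end{lem}

\begin{proof}
Clearly $|\Theta|^{2}=\beta$. Label the slots $1,2,3,1',2',3'$, and let $A_{1},A_{2},A_{3}$ be the values of $\la\Theta,\tau\Theta\ra$ for the transpositions $\tau=(11'),(12'),(22')$. Expanding in the eigenbases gives
\begin{equation}\label{AJ}
A_{1}=16J_{2},\qquad A_{2}=4(J_{1}+J_{2}),\qquad A_{3}=J_{0}+2J_{1}+J_{2}.
\end{equation}
As a quadratic form on $S^{2}\cT$, each $A_{j}$ is a linear combination of the $w_{i}$. We find the coefficients.

Write $t_{a|bc}=e_{a}\otimes(e_{b}\wedge e_{c})$ and $x\odot y=x\otimes y+y\otimes x$, and let $1^{*},2^{*},3^{*}$ stand for $23,31,12$. Highest weight vectors of the four summands are
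\begin{align*}
v_{1}&=t_{1|12}\otimes t_{1|12},\\
v_{2}&=t_{1|12}\odot(t_{1|23}-2t_{2|31}+t_{3|12})+3\,t_{1|13}\odot t_{2|21},\\
v_{3}&=\textstyle\sum t_{1|1a}\odot(2t_{1|bc}-t_{b|c1}-t_{c|1b}),\\
v_{4}&=\textstyle\sum_{j,k\leq3}\big(t_{j|k^{*}}\otimes t_{k|j^{*}}-\frac13t_{j|j^{*}}\otimes t_{k|k^{*}}\big),
\end{align*}
where in $v_{3}$ we sum over the cyclic permutations $(a,b,c)$ of $(2,3,4)$. Evaluating on these, $A_{1}$ has the coefficients $(1,-\frac23,\frac13,-\frac13)$.

The tensor $N\in\Lambda^{4}\otimes S^{2}V$ is obtained from $\Theta$ by permutations of slots. By Pieri's rule it depends only on $\Theta_{3}$. For $v_{3}$ the only nonzero component is $N^{11}=12\,e^{1}\wedge e^{2}\wedge e^{3}\wedge e^{4}$, while $|v_{3}|^{2}=144$. Hence $|N|^{2}=w_{3}$. On the other hand (\ref{wedge}) gives $4|N|^{2}=\beta+A_{1}-4A_{3}$. So $A_{3}$ has the coefficients $(\frac12,\frac1{12},-\frac23,\frac16)$.

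Since $c(21)=0$, the sum of the nine transpositions $(ab')$ acts on the summand $[\nu]$ by $c(\nu)$. Thus $A_{1}+4A_{2}+4A_{3}$ has the coefficients $(5,0,-3,-3)$, and $A_{2}$ has the coefficients $(\frac12,\frac1{12},-\frac16,-\frac56)$. Now solve (\ref{AJ}).
\end{proof}

Combining Lemmas \ref{eigen} and \ref{table} we get
\begin{equation}\label{pql}
\begin{aligned}
q&=\Pi+\tfrac18w_{1}-\tfrac1{12}w_{2}+\tfrac1{24}w_{3}-\tfrac1{24}w_{4},\\
\mu l&=\Pi+\tfrac18w_{1}-\tfrac3{16}w_{2}+\tfrac18w_{3}+\tfrac18w_{4},\\
p&=\tfrac m2-3\Pi+\tfrac18w_{1}+\tfrac34w_{2}-\tfrac98w_{3}-\tfrac38w_{4}.
\end{aligned}
\end{equation}
Likewise Lemma \ref{comm} gives
\begin{equation}\label{rhor}
\sum\lambda_{a}^{2}(\rho_{a}-r_{a})=\tfrac5{16}w_{2},\qquad\sum\lambda_{a}^{2}(\rho_{a}+2r_{a})=\tfrac14w_{3}+\tfrac12w_{4}.
\end{equation}

\begin{prop}
If $n\geq5$ and $m\geq\frac{n-1}{2n}$ then
\begin{align}
0&\leq\tfrac12-w_{1}-w_{2}-w_{3}-w_{4}-8\Pi,\label{I1}\\
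0&\leq-\tfrac{n-2}{8}w_{1}+\tfrac{17n-24}{96}w_{2}+\tfrac{n+2}{24}w_{3}+\tfrac{5n-2}{24}w_{4}-(n-2)\Pi,\label{I2}\\
0&\leq\tfrac m2-\tfrac{9}{4n(n+2)}+\tfrac34(w_{1}+w_{2}+w_{4})-\tfrac94w_{3}-3\Pi.\label{I3}
\end{align}
\end{prop}

\begin{proof}
By Lemma \ref{comm} we have $\frac\beta8-2J_{2}\leq\sum\lambda_{a}^{2}(\frac14-\lambda_{a}^{2})=\frac1{16}-q$. This is (\ref{I1}).

For (\ref{I2}) put $\kappa=\frac{n}{n-2}$. We claim that for every $a$, dropping the label,
\begin{equation}\label{each}
\lambda^{2}\leq\big(\tfrac\kappa6+\tfrac2{15}\big)(\rho-r)+\tfrac\kappa3(\rho+2r).
\end{equation}
The right side increases with $\rho$, so it is enough to prove this with $|r|$ in place of $\rho$.

If $\lambda\geq0$ then $\mu\lambda=\lambda^{2}+r\leq\frac14$, so $\lambda\leq\frac{\mu}{4m}\leq\frac{n\mu}{2n-2}$. Hence $r\geq0$, and the right side is $\kappa\lambda(\mu-\lambda)\geq\lambda^{2}$.

If $\lambda<0$ then $|r|=|\lambda|(\mu+|\lambda|)\leq\frac14-\lambda^{2}$. This forces $|\lambda|\leq\frac4{11}\mu$, because $m\geq\frac25$ and $\frac25(\frac4{11}+\frac{32}{121})>\frac14$. The right side is then $\frac4{15}|\lambda|(\mu+|\lambda|)\geq\lambda^{2}$, and the claim is proved.

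Multiply (\ref{each}) by $\lambda^{2}$ and sum over $a$. By (\ref{rhor}),
\[
q\leq\big(\tfrac{5\kappa}{96}+\tfrac1{24}\big)w_{2}+\tfrac{\kappa}{12}(w_{3}+2w_{4}).
\]
Inserting (\ref{pql}) and multiplying by $n-2$ gives (\ref{I2}).

Finally, the total symmetrization of $\sum\sigma_{\alpha}^{2}S_{\alpha}\otimes S_{\alpha}$ has squared norm $\frac13(p+2J_{0})$. That of $g\otimes g$ has squared norm $\frac13n(n+2)$. Their inner product is $\frac12$, since $\sigma_{\alpha}\tr S_{\alpha}=0$. So $p+2J_{0}\geq\frac{9}{4n(n+2)}$, which is (\ref{I3}).
\end{proof}

\section{The Traces of $W\otimes W$}

We now bring in the orthogonal group. Traceless tensors of symmetry type $\nu$ form an isotypic $O(n)$-module, whose type we also call $\nu$. They vanish if the first two columns of $\nu$ contain more than $n$ boxes, see \cite{We}.

On $V^{\otimes k}$ let $e_{ab}$ be the operator that contracts the slots $a,b$ and then inserts $g$ in their place. Let $\mathcal{E}=\sum_{a<b}e_{ab}$. It is self-adjoint and commutes with $O(n)$ and with the permutations of slots. The following formula is standard.

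\begin{lem}\label{casimir}
On tensors in $V^{\otimes k}$ of $GL(n)$-type $\xi$ and $O(n)$-type $\nu$, the operator $\mathcal{E}$ acts by $\frac12(k-|\nu|)(n-1)+c(\xi)-c(\nu)$.
\end{lem}

\begin{proof}
The Casimir operator of $\mathfrak{so}(n)$ on $V^{\otimes k}$ is $k(n-1)+2\sum_{a<b}((ab)-e_{ab})$. Applying this to traceless tensors, we see that its value on the type $\nu$ is $|\nu|(n-1)+2c(\nu)$. Compare the two expressions.
\end{proof}

\begin{lem}\label{traces}
The tensor $\Theta_{2}$ is the sum of a traceless tensor and a tensor of $O(n)$-type $22$ with squared norm $\frac{4m}{5(n-1)}$. The tensor $\Theta_{3}$ is the sum of a traceless tensor and a tensor of $O(n)$-type $1111$ with squared norm $\frac{12}{n+2}\Pi$. In particular
\begin{equation}\label{I4}
w_{3}\geq\tfrac{12}{n+2}\,\Pi.
\end{equation}
\end{lem}

\begin{proof}
Consider the elements
\[
\Gamma=\sum\lambda_{a}\,\omega_{a}\otimes(\omega_{a}\cdot W),\qquad\Gamma'=\sum\omega_{a}\otimes(\omega_{a}\cdot W)
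\]
of $\Lambda^{2}\otimes\cC=[33]\oplus[321]\oplus[2211]$. We have $\Gamma_{ij}=\frac12\Omega^{ij}\cdot W$, so $\Gamma$ is obtained from $\Theta$ by permutations of slots and depends only on $\Theta_{2}$. By Lemma \ref{comm} and (\ref{rhor}),
\[
|\Gamma|^{2}=\tfrac52w_{2},\qquad\la\Gamma,\Gamma'\ra=8\sum\lambda_{a}(\rho_{a}-r_{a})=-2\mu.
\]
Also $|\Gamma'|^{2}=2(n-1)$, which is half the value of the Casimir operator on the type $22$. So $\Gamma_{0}=\Gamma+\frac{\mu}{n-1}\Gamma'$ is orthogonal to $\Gamma'$.

We claim that $\Gamma_{0}$ is traceless. Contractions within the factor $\cC$ vanish, so we need only contract a slot of $\Lambda^{2}$ with a slot of $\cC$. For $\Gamma$ the result is a constant multiple of
\[
W_{abkp}W_{aplm}+W_{ablp}W_{akpm}+W_{abmp}W_{aklp}=-Q(W)_{bklm},
\]
by the Bianchi identity. For $\Gamma'$ it is a multiple of $W$. So the contraction of $\Gamma_{0}$ is a multiple of $W$. Its inner product with $W$ is a nonzero multiple of $\la\Gamma_{0},\Gamma'\ra=0$, and the claim follows.

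The tensor $\Gamma'$ is built from $g\otimes W$, so it is pure trace and has $O(n)$-type $22$. The trace part of $\Gamma$ is therefore $-\frac{\mu}{n-1}\Gamma'$, with squared norm $\frac{2m}{n-1}$. Multiplying by $\frac25$ gives the first statement.

For $\Theta_{3}$ we use its isometric image $N$. The Bianchi identity gives
\[
\sum_{j}\iota_{j}N^{jk}=\tfrac12\sum_{i,j}\Omega^{ij}\wedge\iota_{k}\Omega^{ij}=\tfrac14\iota_{k}P.
\]
So all contractions of $N$ are linear in $P$, and the trace part of $N$ has $O(n)$-type $1111$. Further
\[
\la N,\mathcal{E}N\ra=|P|^{2}+2\sum_{k}|\tfrac14\iota_{k}P|^{2}=\tfrac32|P|^{2}=12\Pi.
\]
By Lemma \ref{casimir}, $\mathcal{E}$ acts on the trace part by $n+2$. This gives its norm.
\end{proof}

\begin{prop}\label{square}
Every critical Weyl tensor satisfies
\begin{equation}\label{I5}
\begin{aligned}
0\leq{}&\tfrac12-m+\tfrac{2m}{(n-2)(n-3)}-\tfrac12w_{1}-\tfrac{3n-4}{n-3}w_{2}\\
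&+\big(\tfrac32-\tfrac{20}{n}\big)w_{3}-\tfrac12w_{4}+\big(12+\tfrac{120}{n(n+1)}\big)\Pi.
\end{aligned}
\end{equation}
\end{prop}

\begin{proof}
Write $W\otimes W=\sum\Psi_{\xi}$ according to (\ref{pleth}), and let $\Psi=\Psi_{3311}$. We compute $|\Psi|^{2}$ in two ways.

Let $t:S^{2}\cC\to S^{2}\cT$ contract the first slots of the two factors, so that $t(W\otimes W)=\Theta$. Let $D$ be the sum of the sixteen transpositions between the two factors. As $c(22)=0$, it acts on $\Psi_{\xi}$ by $c(\xi)$. We examine $tD(W\otimes W)$. The transposition of the two contracted slots contributes $\Theta$. The six that move exactly one contracted slot produce a trace of $W$, which vanishes. The other nine commute with $t$. Hence
\[
\sum c(\xi)\,t\Psi_{\xi}=6\Theta_{1}+\Theta_{2}-2\Theta_{3}-2\Theta_{4},\qquad\sum t\Psi_{\xi}=\Theta.
\]
By the branching rule, $t\Psi_{\xi}$ contains only symmetry types $\nu\subset\xi$. Among the types in (\ref{pleth}), $42$ and $222$ do not lie in $3311$, the type $3111$ lies only in $3311$, and $321$ lies only in $422$ and $3311$. The last two have contents $2$ and $-2$. It follows that
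\[
t\Psi=\tfrac14\Theta_{2}+\Theta_{3}.
\]

Let a superscript $\nu$ denote the component of $O(n)$-type $\nu$. Since $W$ is traceless,
\[
\la\Psi^{\nu},\mathcal{E}\Psi^{\nu}\ra=\la\mathcal{E}(W\otimes W),\Psi^{\nu}\ra=16\la\Theta,t\Psi^{\nu}\ra=4|\Theta_{2}^{\nu}|^{2}+16|\Theta_{3}^{\nu}|^{2}.
\]
By Lemma \ref{casimir}, $\mathcal{E}$ acts on $\Psi^{\nu}$ by $n-3$, $2n-4$, $n$ and $2n+2$ for $\nu=321$, $22$, $3111$ and $1111$. Lemma \ref{traces} therefore gives
\begin{equation}\label{psi}
\begin{aligned}
|\Psi|^{2}\geq{}&\frac{4}{n-3}\Big(w_{2}-\frac{4m}{5(n-1)}\Big)+\frac{4}{2n-4}\cdot\frac{4m}{5(n-1)}\\
&+\frac{16}{n}\Big(w_{3}-\frac{12\Pi}{n+2}\Big)+\frac{16}{2n+2}\cdot\frac{12\Pi}{n+2}.
\end{aligned}
\end{equation}
The difference between the two sides is the squared norm of the traceless part of $\Psi$.

For the second computation consider
\[
\varphi^{abcd}=2\Omega^{ab}\wedge\Omega^{cd}+\Omega^{ac}\wedge\Omega^{bd}-\Omega^{ad}\wedge\Omega^{bc}.
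\]
This is an element of $\Lambda^{4}\otimes\cC$, so by Pieri's rule it depends only on $\Psi$. By (\ref{wedge}),
\[
\sum|\Omega^{ab}\wedge\Omega^{cd}|^{2}=\tfrac14+4q-\beta,\qquad\sum\la\Omega^{ab}\wedge\Omega^{cd},\Omega^{ac}\wedge\Omega^{bd}\ra=\tfrac\beta2-p-q,
\]
and $|\varphi|^{2}$ is six times the sum of these. Hence
\[
Z:=1-2\beta-4p+12q=\tfrac23|\varphi|^{2}=\gamma|\Psi|^{2}
\]
for a constant $\gamma$ that depends on neither $W$ nor $n$.

To find $\gamma$, let $W$ be the normalized Weyl tensor of $\mathbb{CP}^{2}$ on $\mathbb{R}^{4}$. Its nonzero $\lambda_{a}$ are $(2,-1,-1)/\sqrt{24}$, and each of them occurs three times among the $\sigma_{\alpha}$. So $m=\frac38$, $\beta=\frac14$, $q=\Pi=\frac1{32}$, $p=\frac3{32}$ and $Z=\frac12$. In dimension four there are no traceless tensors of type $321$, $3111$ or $3311$. So both brackets in (\ref{psi}) vanish, equality holds, and $|\Psi|^{2}=\frac1{10}+\frac1{10}$. Thus $\gamma=\frac52$.

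Returning to a general $W$, we see that (\ref{psi}) reads
\[
Z\geq\frac{10w_{2}}{n-3}-\frac{4m}{(n-2)(n-3)}+\frac{40w_{3}}{n}-\frac{240\,\Pi}{n(n+1)}.
\]
By (\ref{pql}) we have $Z=1-2m+24\Pi-w_{1}-6w_{2}+3w_{3}-w_{4}$, and (\ref{I5}) follows.
\end{proof}

\section{An Eigenvalue of High Multiplicity}

So far we have not used that $W$ is full. Let $X_{ij}$ denote $X$ acting on the factors $i,j$ of $V^{\otimes3}$, and put $\cX=X_{12}+X_{23}+X_{31}$. This symmetric operator commutes with permutations of the factors, so it preserves $\cT$. Comparing with the definition of $Q$ we see that
\[
\cX\,W(v,\cdot,\cdot,\cdot)=Q(W)(v,\cdot,\cdot,\cdot)=\mu\,W(v,\cdot,\cdot,\cdot).
\]
If $W$ is full, then $\mu$ is therefore an eigenvalue of $\cX$ on $\cT$ of multiplicity at least $n$. Let $M_{k}$ be the trace of $\cX^{k}$ on $\cT$.

\begin{lem}\label{moments}
We have $M_{2}=n-1$, $\ M_{3}=(n-3)s+(n-7)l$ and
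\[
M_{4}=(n-4)p+(n+4)q+\tfrac72\beta-5J_{0}+2J_{1}-13J_{2}.
\]
\end{lem}

\begin{proof}
Let $\zeta$ be a cyclic permutation of the three factors. Since $V^{\otimes3}=S^{3}\oplus\Lambda^{3}\oplus2\cT$, we have
\[
M_{k}=\tfrac13\tr\cX^{k}-\tfrac13\tr(\zeta\cX^{k}),
\]
with both traces taken on $V^{\otimes3}$. Expand $\cX^{k}$ into words in the letters $X_{12},X_{23},X_{31}$, and substitute $X=2\sum\lambda_{a}\omega_{a}\otimes\omega_{a}$.

\emph{The first trace.} A word that meets some factor exactly once has trace zero, because $\tr\omega_{a}=0$. Let $E,F,G$ stand for distinct letters. The word $E^{k}$ has trace $n\tr X^{k}$, and each of the six words $EFG$ has trace $-8l$. The remaining words of length four are, up to cyclic rotation,
\[
\begin{array}{c|cccc}
\text{word} & EEFF & EFEF & EEFG & EFEG\\ \hline
\text{number} & 12 & 6 & 24 & 12\\
\text{trace} & \beta & 16J_{2} & -4\sum\lambda_{a}^{2}r_{a} & 4\sum\lambda_{a}^{2}r_{a}
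\end{array}
\]
For the last two we used $r_{a}=4\sum\lambda_{b}\lambda_{c}\tr(\omega_{a}\omega_{b}\omega_{c})^{2}$. With Lemma \ref{comm} we get
\begin{gather*}
\tfrac13\tr\cX^{2}=n,\qquad\tfrac13\tr\cX^{3}=n(s+l)-16l,\\
\tfrac13\tr\cX^{4}=n(p+q)+4\beta+16J_{1}+16J_{2}.
\end{gather*}

\emph{The second trace.} Choose $\zeta$ so that $\tr(\zeta\,Y_{1}\otimes Y_{2}\otimes Y_{3})=\tr(Y_{1}Y_{2}Y_{3})$. A word of length $k$ then gives the trace of a product of $2k$ matrices $\omega_{a}$, in which each label occurs twice and is summed with weight $2\lambda_{a}$. We record the pattern of labels as a chord diagram on a circle, with one chord for each letter.

Number the letters $X_{12},X_{23},X_{31}$ by $0,1,2\in\mathbb{Z}_{3}$. In the word $x_{1}\dots x_{k}$, the chords $i<j$ cross unless $x_{j}=x_{i}+1$. By symmetry, $\frac13\tr(\zeta\cX^{k})$ is the sum over the words with $x_{1}=0$. For $k\leq4$, a diagram in which some chord crosses no other has a chord with adjacent ends, and it contributes zero by (\ref{basic}). The other diagrams are listed below, with the strings $x_{2}\dots x_{k}$ that produce them.
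\[
\begin{array}{l|l|l}
\text{diagram} & x_{2}\dots x_{k} & \text{value}\\ \hline
abab & 0,\ 2 & 1/2\\ \hline
abcabc & 00,\ 02,\ 22 & s-l\\
babcac & 10,\ 20,\ 21 & -2l\\ \hline
abcdabcd & 000,\ 002,\ 022,\ 222 & p-q\\
abcdbacd & 020,\ 100,\ 202,\ 221 & J_{0}-J_{2}\\
abcdbadc & 210 & J_{0}-2J_{1}+J_{2}\\
abdcdabc & 010,\ 021,\ 102,\ 110, & 2J_{1}+2J_{2}\\
 & 200,\ 211,\ 212,\ 220 & \\
cacbadbd & 101,\ 120,\ 121,\ 201 & 4J_{2}\\
ababcdcd & 011,\ 112 & \beta/4
\end{array}
\]
The values are found as follows. If all chords cross, the value is the trace of $X^{k}$ composed with the flip of $V\otimes V$. A chord that encloses a single endpoint is removed by the last identity in (\ref{basic}). For any two chords we may also use
\[
4\sum\lambda_{a}\lambda_{b}(\omega_{a}\omega_{b})_{ij}(\omega_{a}\omega_{b})_{kl}=(X^{2})_{ik,jl}=\sum\sigma^{2}S_{ik}S_{jl}+\sum\lambda^{2}\omega_{ik}\omega_{jl}.
\]
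In particular $4\sum\lambda_{a}\lambda_{b}\omega_{a}\omega_{b}\omega_{a}\omega_{b}=\frac12B$. These rules give the last column.

Adding up, $\frac13\tr(\zeta\cX^{k})$ equals $1$ for $k=2$ and $3s-9l$ for $k=3$. For $k=4$ it equals
\[
4(p-q)+\tfrac12\beta+5J_{0}+14J_{1}+29J_{2}.
\]
Subtracting these from the first traces proves the lemma.
\end{proof}

\begin{remark}
The Weyl tensor of $S^{3}\times S^{3}$ provides a check. With $\epsilon^{2}=1/360$ it has $\mu=10\epsilon$, $(s,l)=(1530,90)\epsilon^{3}$ and
\[
(\beta,p,q,J_{0},J_{1},J_{2})=(21600,21690,630,6255,45,315)\,\epsilon^{4}.
\]
The nonzero eigenvalues of $\cX$ on $\cT$ are $10\epsilon,5\epsilon,-5\epsilon$, with multiplicities $6,18,30$. This agrees with Lemma \ref{moments}. Equality holds in (\ref{I5}).
\end{remark}

\begin{prop}
If $W$ is full and $m\geq\frac{n-1}{2n}$ then
\begin{equation}\label{I6}
\begin{aligned}
0\leq{}&-\tfrac{3n}{2(n-1)}m+\tfrac{n-1}{4}w_{1}+\tfrac{8n+37}{12}w_{2}+\tfrac{109-13n}{12}w_{3}\\
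&-\tfrac{5(n-1)}{12}w_{4}-(2n-4)\Pi.
\end{aligned}
\end{equation}
\end{prop}

\begin{proof}
Let $\theta=\frac3{n-1}$. The operator $(\cX^{2}+\theta\mu\cX)^{2}$ on $\cT$ is nonnegative, and it has the eigenvalue $m^{2}(1+\theta)^{2}$ at least $n$ times. Hence
\[
M_{4}+2\theta\mu M_{3}+\theta^{2}mM_{2}\geq nm^{2}(1+\theta)^{2}\geq\frac{(n+2)^{2}}{2(n-1)}\,m.
\]
By Lemmas \ref{moments} and \ref{eigen} we have $\mu M_{3}=\frac{n-3}{2}m-2(n-1)\mu l$. By Lemma \ref{table} and (\ref{pql}),
\[
M_{4}=\tfrac{n-4}{2}m+\tfrac{n+5}{4}w_{1}+\tfrac{4n+5}{6}w_{2}+\tfrac{127-13n}{12}w_{3}+\tfrac{23-5n}{12}w_{4}+(16-2n)\Pi.
\]
Insert these, and use the expression (\ref{pql}) for $\mu l$.
\end{proof}

\section{The Maximum of the Potential}

We can now put the inequalities together.

\begin{proof}[Proof of Proposition A]
Suppose that $m\geq\frac{n-1}{2n}$. To (\ref{I6}) we add (\ref{I5}), (\ref{I1}), (\ref{I2}) and (\ref{I3}), with the nonnegative weights given in the upper half of the table below. The result has the form
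\begin{equation}\label{final}
0\leq k_{0}(m)+k_{1}w_{1}+k_{2}w_{2}+k_{3}w_{3}+k_{4}w_{4}+k_{5}\Pi.
\end{equation}
Here $k_{0}$ is an affine function of $m$ with negative slope. The lower half of the table lists the coefficients.
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|c|c|c}
 & n=5 & n=6 & n\geq7\\ \hline
\text{weight of (\ref{I5})} & \frac32 & \frac{15}{8} & \frac{5n-6}{12}\\
\text{weight of (\ref{I1})} & \frac9{20} & \frac78 & \frac{11}{12}\\
\text{weight of (\ref{I2})} & 2 & 3 & 3\\
\text{weight of (\ref{I3})} & \frac54 & 0 & 0\\ \hline
k_{0}(\frac{n-1}{2n}) & -\frac{3}{560} & -\frac5{192} & -\frac{n^{3}-7n^{2}+2n+12}{12n(n-2)(n-3)}\\
k_{1} & -\frac1{80} & -\frac{33}{16} & -\frac{2n+1}{6}\\
k_{2} & -\frac3{40} & -\frac5{48} & -\frac{5(n^{2}-19n+120)}{96(n-3)}\\
k_{3} & -\frac{221}{80} & -\frac{35}{48} & -\frac{n^{2}+2n-30}{3n}\\
k_{4} & -\frac1{80} & -\frac{19}{48} & -\frac12\\
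k_{5} & \frac{93}{20} & \frac67 & \frac{10(5n-6)}{n(n+1)}-\frac{10}{3}
\end{array}
\]
In every column $k_{0},\dots,k_{4}$ are negative. By (\ref{I4}),
\[
k_{3}w_{3}+k_{5}\Pi\leq\Big(\frac{12k_{3}}{n+2}+k_{5}\Big)\Pi.
\]
The bracket equals $-\frac3{35}$ for $n=5$ and $-\frac{53}{224}$ for $n=6$. For $n\geq7$ it equals
\[
-\frac{22}{3}+\frac{10(5n-6)}{n(n+1)}+\frac{120}{n(n+2)},
\]
which decreases in $n$ and is $-\frac14$ at $n=7$. Since $\Pi$ and the $w_{i}$ are nonnegative, the right side of (\ref{final}) is negative. This is a contradiction.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $R$ be any maximizer on the unit sphere, so that $Q(R)=\mu R$ with $\mu\geq c_{n}/2$. If $Rc\neq0$, then $\mu=c_{n}/2$ and $R=I/|I|$ by Lemma \ref{ricci}.

Otherwise $R$ is a critical Weyl tensor. It is the extension by zero of a full critical Weyl tensor on $(\ker B)^{\perp}$, with the same $\mu$. Let $k$ be the dimension of this subspace. Then $k\geq4$, since there are no Weyl tensors in lower dimensions. If $k\geq5$, then Proposition A gives $\mu^{2}<\frac{k-1}{2k}\leq\frac{n-1}{2n}$, which is impossible.

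So $k=4$, and we argue as in \cite{Hu}. The operator $X$ on $\Lambda^{2}$ consists of two traceless $3\times3$ blocks $W^{\pm}$, with $|W^{+}|^{2}+|W^{-}|^{2}=\frac14$. We have
\[
\mu=12\tr(W^{+})^{3}+12\tr(W^{-})^{3}\leq\tfrac{12}{\sqrt6}\big(|W^{+}|^{3}+|W^{-}|^{3}\big)\leq\sqrt{3/8}=c_{4}/2.
\]
Equality holds exactly when one block vanishes and the eigenvalues of the other are a positive multiple of $(2,-1,-1)$. Since $\mu\geq c_{n}/2$, we must have $n=4$ and equality. Thus $R$ is a multiple of the Weyl tensor of $\mathbb{CP}^{2}$.
\end{proof}

\section{Ricci Flows with Extremal Curvature}

By Hamilton's evolution equation \cite{Ha2} and the Main Theorem,
\begin{equation}\label{heat}
(\partial_{t}-\Delta)|Rm|^{2}=-2|\nabla Rm|^{2}+4\la Q(Rm),Rm\ra\leq2c_{n}|Rm|^{3}.
\end{equation}
For $t_{0}<t$ the maximum principle gives $K(t)^{-1}\geq K(t_{0})^{-1}-c_{n}(t-t_{0})$. This is the monotonicity in Theorem \ref{thm1}. All the equality cases follow from one lemma.

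\begin{lem}\label{rigid}
Let $(M_{i},g_{i}(t))$, $t\in[a,b]\subset(-\infty,0)$, be Ricci flows such that $K_{i}(t)\to k(t):=(c_{n}|t|)^{-1}$ uniformly. Then $M_{i}$ is closed for large $i$, and
\[
\sup_{M_{i}}\Big|Rm[g_{i}(b)]-\frac{I}{2(n-1)|b|}\Big|\to0.
\]
\end{lem}

\begin{proof}
Call a sequence of points $x_{i}\in M_{i}$ extremal if $|Rm|(x_{i},b)\to k(b)$. Such sequences exist. Given one, pull back the flows by the exponential map of $g_{i}(b)$ at $x_{i}$ to a ball of a small fixed radius $\delta$. By the estimates of Shi \cite{Sh}, a subsequence converges smoothly to a Ricci flow on this ball for $t\in(a,b]$.

On the limit, the function $k^{2}-|Rm|^{2}$ is nonnegative and vanishes at the center at time $b$. Since $k'=c_{n}k^{2}$, it is a supersolution of the heat equation by (\ref{heat}). The strong maximum principle shows that it vanishes identically. So equality holds in the Main Theorem at every point of the limit.

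By connectedness the same one of the two equality cases occurs everywhere. The second would make the limit Ricci flat and hence static, whereas $k$ increases. So the limit has constant positive curvature. Its value at time $b$ is $\frac{1}{2(n-1)|b|}$.

It follows that $Rm[g_{i}(b)]$ converges uniformly to this constant curvature tensor on $B(x_{i},\delta/2)$. In particular any sequence of points in these balls is again extremal. Repeating the argument finitely many times, we obtain uniform convergence on $B(x_{i},d)$ for any fixed $d$. If $d$ is large, Myers' argument shows that $B(x_{i},d)=M_{i}$ for large $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
If $T<\infty$ then $K$ is unbounded near $T$. So the monotone function $K(t)^{-1}+c_{n}t$ tends to $c_{n}T$, and $(T-t)K(t)\geq c_{n}^{-1}$ for all $t$.

If equality holds at $t=0$, the monotone function has the same value at both ends of $[0,T)$ and is constant. We apply Lemma \ref{rigid} to a constant sequence and find that $g(t)$ has constant positive curvature for all $t>0$, and hence for $t=0$. Conversely, spherical space forms attain equality.

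Suppose that $(T-t_{i})K(t_{i})\to c_{n}^{-1}$ with $t_{i}\to T$, and put $\tau_{i}=T-t_{i}$. By monotonicity the flows $\tau_{i}^{-1}g(T+\tau_{i}t)$ satisfy the hypothesis of Lemma \ref{rigid} on $[-1,-\frac12]$. So $M$ is closed, and at suitable times its curvature is as close to constant as we please after scaling. The flow then shrinks to a round point, by \cite{Ha1} for $n=3$ and \cite{Hu} for $n\geq4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
On a nonflat ancient flow, monotonicity gives $K(t)^{-1}\leq c_{n}|t|+C$ as $t\to-\infty$. This proves the inequality.

Suppose that $|t_{i}|K(t_{i})\to c_{n}^{-1}$ with $t_{i}\to-\infty$. Then the flows $|t_{i}|^{-1}g(|t_{i}|t)$ satisfy the hypothesis of Lemma \ref{rigid} on $[-1,-\frac12]$. So $M$ is closed. Let $\mathrm{scal}$ be the scalar curvature and $Rm^{\circ}=Rm-\frac{\mathrm{scal}}{n(n-1)}I$. At the times $t_{i}/2$ we have $\mathrm{scal}>0$ and $\sup|Rm^{\circ}|/\mathrm{scal}\to0$. For $n\geq4$ the condition $|Rm^{\circ}|\leq\varepsilon\,\mathrm{scal}$ is preserved by the flow for every sufficiently small $\varepsilon$, see \cite{Hu}. For $n=3$ the same is true of $Rc\geq(\frac13-\varepsilon)\,\mathrm{scal}\,g$, see \cite{Ha1}. Hence $Rm^{\circ}=0$ at all times.

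A nonflat shrinking soliton as in the statement generates a Ricci flow with $K(t)=K(0)/(1-t)$. Its lifespan is $T=1$, and $K(0)\leq c_{n}^{-1}$ by assumption. So we are in the equality case of Theorem \ref{thm1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
On an Einstein manifold $\Delta W+2Q(W)=2\Lambda W$. Therefore
\[
\int_{M}|\nabla W|^{2}+2\Lambda|W|^{2}-2\la Q(W),W\ra=0.
\]
The hypothesis says that $c_{n}|W|\leq2\Lambda$. Since $n\geq5$, the Main Theorem gives $2\la Q(W),W\ra<c_{n}|W|^{3}$ wherever $W\neq0$. So the integrand is nonnegative, and positive at such points. Hence $W=0$.
\end{proof}

\end{document}
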